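# Sharp local smoothing for wave equations with $C^{1,1}$ coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp $L^p$ local smoothing estimate, up to an $\varepsilon$ loss, for wave equations with $C^{1,1}$ coefficients on $\mathbb R^d$ when $p\ge 2+4/d$. This range is optimal for $d=2$ and $d=3$, even for smooth coefficients. For $d=2$ we obtain the sharp $L^p$–$L^q$ estimates for all $2\le p\le q<\infty$.

## 1. Introduction

Let $d\ge2$, and let $g$ be a real, symmetric, uniformly elliptic matrix on $\mathbb R^d$. We assume $g\in C^{1,1}$, meaning that $g$, $\partial g$ and $\partial^2g$ are bounded. Put $L=-\operatorname{div}g\nabla$. For solutions of $\partial_t^2u+Lu=0$ with data $(u_0,u_1)$, and for $2\le p\le q<\infty$, consider
$$\|u\|_{L^q([0,1]\times\mathbb R^d)}\lesssim\|u_0\|_{W^{\alpha,p}}+\|u_1\|_{W^{\alpha-1,p}}.\tag{1.1}$$
Already for $g=I$ this requires
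$$\alpha\ge\alpha(p,q):=\max\Big\{\tfrac{d+1}2\big(\tfrac1p-\tfrac1q\big),\ \tfrac{d-1}2-\tfrac{d+1}q+\tfrac1p\Big\}.$$
We call an estimate *sharp* if it holds for every $\alpha>\alpha(p,q)$.

### Previous results

For rough coefficients, the best result I know of is due to Rozendaal and Schippa [RS], who use the bilinear estimates of Schippa and Tataru [ST]. Let
$$\mathfrak Q=\Big(\tfrac{(d-1)(d+3)}{2(d^2+2d-1)},\ \tfrac{(d-1)(d+1)}{2(d^2+2d-1)}\Big).$$
They prove the sharp estimate when $2<p<q$ and $(1/p,1/q)$ lies in one of the two triangles with vertices $\mathfrak Q,(1,0),(0,0)$ and $\mathfrak Q,(1,0),(\frac12,\frac12)$. For $d\ge4$ they also assume $g\in C^r$ with $r>\max\{1+(d-1)(\frac12-\frac1p),\alpha(p,q)\}$.

On the diagonal $2<p=q<\infty$, which is the setting of Sogge's conjecture, none of their estimates is sharp. Their gain over the fixed-time bounds of [HR] is at most $\frac{d-1}{d+1}\cdot\frac1p$, rather than $\frac1p$.

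For smooth coefficients, the gain of almost $1/p$ derivatives is known in the following cases:

- $p\ge2\frac{d+1}{d-1}$ [BHS];
- $d=2$ and $p\ge4$ [GWZ, GLMX];
- $d$ odd and $p\ge2+\frac8{3d-3}$ [GHLW].

See [GHLW, W1] for even $d\ge4$. The Euclidean conjecture has been announced by OpenAI; see [W2]. For variable coefficients, however, Minicozzi and Sogge [MS] showed that the gain can fail when $d=3$ and $p<10/3$. Their Laplace–Beltrami operators are conjugate to operators of our form, up to a smooth potential.

### New results

Put $p_*=2+4/d$.

**Theorem 1.** *Let $g\in C^{1,1}$, $\beta\in C_c^\infty(0,\infty)$ and $\varepsilon>0$. For $\lambda\ge1$,*
$$\|e^{\pm it\sqrt L}\beta(\sqrt L/\lambda)f\|_{L^p([0,1]\times\mathbb R^d)}\lesssim\lambda^{\frac{d-1}2-\frac dp+\varepsilon}\|f\|_p,\qquad p_*\le p\le\infty.$$

Let $\mathfrak P=(1/p_*,1/p_*)$ and $\mathfrak S=(\frac12,\frac{d-1}{2(d+1)})$. Put $\mathfrak Q'=\mathfrak P$ if $d=2$, and $\mathfrak Q'=\mathfrak Q$ otherwise. Define
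$$\mathcal R=\operatorname{conv}\{(0,0),(\tfrac12,0),\mathfrak S,\mathfrak Q',\mathfrak P\}\ \cup\ \operatorname{conv}\{\mathfrak S,\mathfrak Q',(\tfrac12,\tfrac12)\}.$$

**Theorem 2.** *Let $g\in C^{1,1}$, $(1/p,1/q)\in\mathcal R$ and $q<\infty$. If $\alpha(p,q)\ge3$, which is possible only for $d\ge8$, assume also that $g\in C^r$ for some $r>\alpha(p,q)-1$. Then (1.1) holds for all $\alpha>\alpha(p,q)$. This includes:*

1. *all $p=q\ge2+4/d$, in every dimension;*
2. *all $2\le p\le q<\infty$, when $d=2$.*

Thus the sharp region of [RS] is strictly enlarged in every dimension, and the condition $r>1+(d-1)(\frac12-\frac1p)$ is removed. For example:

| | [RS] | Theorem 2 (sharp) |
|---|---|---|
| $d=2,\ p=q=4$ | $\alpha>3/16$ | $\alpha>0$ |
| $d=3,\ p=q=10/3$ | $\alpha>4/15$ | $\alpha>1/10$ |

We do not treat the endpoint $\alpha=\alpha(p,q)$, which [RS] reach in part of their region. For $d\ge4$ we do not reach the range known for smooth metrics. We use [RS] only to interpolate with $\mathfrak Q$ when $d\ge3$. Theorem 1 and items 1 and 2 are independent of it.

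### Method and credits

We iterate a weighted version of the wave envelope norm of Guth, Wang and Zhang [GWZ]. Each step increases the time scale by a small power of $\lambda$, so that a constant-coefficient model applies, as in [BHS].

For wide envelopes the model is free transport. We handle it by a Heisenberg-group version of velocity averaging [GLPS]. For narrow envelopes the model is the Schrödinger equation, because we work in a thin spectral window. This adapts the thin truncated cones of [BD, GWZ]. The required Schrödinger estimate is Theorem 3.1. Its proof uses the broad–narrow method [BG] and, as in [GHLW], interpolation with refined decoupling.

The wave packets and the truncation of coefficients go back to Smith [S]. Absorbing the rough remainder in a flow-invariant norm follows [HR].

**Notation.** We write $n=d-1$. In Sections 2–7, $p=p_*$, so $p/2-1=2/d$, and $r$ denotes a scale. Sums over $s,s',\sigma$ are dyadic. Exponents denoted by $C$ depend only on $d$, while $M$ is arbitrarily large.

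## 2. An averaging lemma

Give $\mathbb R^n\times\mathbb R^n\times\mathbb R$ the Heisenberg product
$$(X,V,H)(a,b,c)=(X+a,\ V+b,\ H+c-V\cdot a).$$
Let $R_\gamma m(\zeta)=m(\zeta\gamma)$. Let $S_\sigma$ be the average of $R_\gamma$ over $B_\sigma=\{|a|,|b|\le\sigma,\ |c|\le\sigma^2\}$. Let $\mathcal Tm(T,\cdot)$ be the pushforward of $m$ under
$$\pi_T(X,V,H)=(X+TV,\ H-T|V|^2/2).$$

**Lemma 2.1.** *Let $1\le q\le2$, let $K\ge2$ be dyadic, and let $m$ be a finite positive measure supported where $|V|\lesssim1$. Then*
$$\|\mathcal TS_{1/K}m\|^q_{L^q(|T|\le1)}\lesssim(\log K)^q\sum_{1/K\le\sigma\le1}\sigma^{q-1}\int(S_\sigma m)^{q-1}\,dm.$$
*The same holds on $\mathbb R^{2n}$, with the variable $H$ omitted.*

*Proof.* We first show that, for any function $m$ supported where $|V|\lesssim1$,
$$\|\mathcal T(m-R_\gamma m)\|_q\lesssim\sigma^{1-1/q}\|m\|_q,\qquad\gamma\in B_\sigma,\ \sigma\le1.\tag{2.1}$$
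This is trivial for $q=1$, so by interpolation we may take $q=2$. Every $\gamma\in B_\sigma$ is a product of at most six elements of $B_\sigma$ of the form $(a,0,0)$ or $(0,b,0)$. It suffices to treat these.

Let $h(V)$ be the Fourier transform of $m$ in $(X,H)$ at a fixed frequency $(k,\ell)$, and put $P(V)=k\cdot V-\ell|V|^2/2$. The Fourier transform of $\mathcal Tm$ is $\int e^{-iTP}h\,dV$. The level sets of $P$ are spheres or hyperplanes, so they have bounded area in $\{|V|\lesssim1\}$. The coarea formula, Plancherel and Cauchy–Schwarz give
$$\int_{\mathbb R}\Big|\int e^{-iTP}h\,dV\Big|^2dT\lesssim\int\frac{|h|^2}{|\nabla P|}\,dV.\tag{2.2}$$
Translation by $(a,0,0)$ multiplies $h$ by $e^{ia\cdot\nabla P}$. Since $|1-e^{ia\cdot\nabla P}|^2\lesssim\sigma|\nabla P|$, (2.1) follows in this case.

For $(0,b,0)$ we must estimate $\int(e^{-iTP(V)}-e^{-iTP(V-b)})h(V)\,dV$. The set $|\nabla P|\le2\sigma|\ell|$ is a ball of radius $2\sigma$, and it contributes $O(\sigma^{n/2}\|h\|_2)$. Outside it, $|\nabla P(V-b)|\approx|\nabla P(V)|$, and $\Delta P:=P(V)-P(V-b)$ is $O(\sigma|\nabla P|)$. Where $|\nabla P|\ge1/\sigma$, apply (2.2) to each exponential separately. On the remaining set, expand $1-e^{iT\Delta P}$ in powers of $T$ and apply (2.2) to each term, using $|\Delta P|^{2j}\le C^j\sigma|\nabla P|$. This proves (2.1).

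Now put $\sigma_j=2^j/K$ and $m_j=S_{\sigma_j}\cdots S_{\sigma_0}m$, for $\sigma_j\le1$. Then $m_j\lesssim S_{C\sigma_j}m$, so the doubling property gives
$$\|m_j\|_q^q\lesssim\int(S_{\sigma_j}m)^{q-1}dm.$$
Write $m_0$ as a telescoping sum. Apply (2.1) to each difference $m_j-S_{\sigma_{j+1}}m_j$, and the trivial bound $\|\mathcal Tm_j\|_q\lesssim\|m_j\|_q$ to the last term. This proves the lemma. Without $H$, the proof is the same with $\ell=0$. ∎

## 3. A weighted envelope estimate for the paraboloid

Fix $\Upsilon\in\mathcal S(\mathbb R^{1+n})$ with compact Fourier support. For $J\ge1$ and $\gamma=(y,\eta)\in\mathbb R^n\times[-1,1]^n$, put
$$v_\gamma(t,x)=e^{i(\eta\cdot x-t|\eta|^2/2)}\,\Upsilon\Big(\frac tJ,\frac{x-y-t\eta}{J^{1/2}}\Big),\qquad|\gamma-\gamma'|=\frac{|y-y'|}J+|\eta-\eta'|.$$

**Theorem 3.1.** *Let $\gamma$ range over a finite $cJ^{-1/2}$-separated set. Let $v=\sum c_\gamma v_\gamma$ and*
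$$D_\gamma=\sup_{J^{-1/2}\le\sigma\le1}\sigma^{1-2n}J^{-n/2}\sum_{|\gamma'-\gamma|\le\sigma}|c_{\gamma'}|^2.$$
*Then*
$$\|v\|_{L^p(\mathbb R^d)}^p\lesssim_\varepsilon J^{\varepsilon}J^{1+n/2}\sum_\gamma|c_\gamma|^2D_\gamma^{2/d}.$$
*The constant is uniform for $\Upsilon$ in a bounded subset of $\mathcal S$ with Fourier support in a fixed ball.*

Let $T_\gamma=\{|t|\le J^{1+\varepsilon'},\ |x-y-t\eta|\le J^{1/2+\varepsilon'}\}$, where $\varepsilon'\ll\varepsilon$. In this section $\lessapprox$ allows a factor $J^{O(\varepsilon')}$. We use three known theorems.

- **Decoupling** [BD]. If the $F_\tau$ have spectra in the $O(B^{-2})$-neighbourhoods of boundedly overlapping $B^{-1}$-caps of the paraboloid in $\mathbb R^k$, then $\|\sum F_\tau\|_q\lesssim_\varepsilon B^\varepsilon(\sum\|F_\tau\|_q^2)^{1/2}$ for $2\le q\le2\frac{k+1}{k-1}$.
- **Multilinear restriction** [BCT]. If $F_1,\dots,F_d$ have spectra in the $O(J^{-1/2})$-neighbourhoods of transverse caps of the paraboloid in $\mathbb R^d$, and $Q$ is a $J^{1/2}$-cube, then $\int_Q\prod|F_j|^{2/n}\lessapprox|Q|\prod(|Q|^{-1}\|F_j\|_2^2)^{1/n}$.
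- **Refined decoupling** [GIOW, Theorem 4.2]. Let $p_0=2+4/n$, and suppose that the $|c_\gamma|$ are comparable. If $U$ is a union of $J^{1/2}$-cubes, each meeting at most $\mu$ of the tubes $T_\gamma$, then $\int_U|v|^{p_0}\lessapprox\mu^{2/n}\sum\|c_\gamma v_\gamma\|_{p_0}^{p_0}$.

*Proof of Theorem 3.1.* Let $\mathbf C(J)$ be the best constant in the inequality without the factor $J^\varepsilon$. Since $D_\gamma\ge J^{-1/2}|c_\gamma|^2$, we have $\mathbf C(J)\lesssim J^C$, and errors of size $J^{-M}\sum|c_\gamma|^p$ are negligible.

Take a large integer $B=B(\varepsilon)$ and assume $J\ge B^4$. Split $[-1,1]^n$ into cubes $\tau$ of side $2/B$, and write $v=\sum v_\tau$ accordingly. Tile $\mathbb R^d$ by $B^2$-cubes $\Delta$. Call $\tau$ *significant* for $\Delta$ if $\|v_\tau\|_{L^p(\Delta)}\ge\frac12B^{-n}\|v\|_{L^p(\Delta)}$. Call $\Delta$ *narrow* if its significant cubes lie within $O(1/B)$ of an affine hyperplane, and *broad* otherwise.

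**Narrow cubes.** There are $O(B^{n-1})$ significant cubes. Their caps lie within $O(B^{-2})$ of a cylinder over the paraboloid in $\mathbb R^{n}$. Localize to $\Delta$, apply decoupling with Fubini and Hölder, and sum. This gives
$$\sum_{\Delta\text{ narrow}}\|v\|^p_{L^p(\Delta)}\le C_\varepsilon B^{\varepsilon+2(n-1)/d}\sum_\tau\|v_\tau\|_p^p.$$
For $n=1$ this is just the triangle inequality.

The change of variables $(t,x)\mapsto(t/B^2,(x-t\eta_\tau)/B)$, with $\eta_\tau$ the centre of $\tau$, turns $v_\tau$ into a modulated sum of the same form at scale $J/B^2$. It multiplies the distances $|\gamma-\gamma'|$ by $B$, so the new densities are at most $B^{1-n}D_\gamma$. Hence the narrow cubes contribute at most $C_\varepsilon B^\varepsilon\mathbf C(J/B^2)$ to $\mathbf C(J)$.

**Broad cubes.** Each broad $\Delta$ has $d$ significant cubes $\tau_j$ whose caps are transverse, with a constant depending on $B$. Thus
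$$\|v\|_{L^p(\Delta)}^p\lesssim_B\prod_j\sup_\Delta|v_{\tau_j}|^{p/d}.$$
A function $h$ with bounded spectrum satisfies $\sup_\Delta|h|^{p/d}\lesssim_B\int|h(w+a)|^{p/d}\langle a\rangle^{-M}da$ for all $w\in\Delta$. It therefore suffices to estimate $\int\prod_j|v_j|^{p/d}$, where $v_j=v_{\tau_j}(\cdot+a_j)$ and $|a_j|\le J^{1/4}$.

By rapid decay we may localize to one $J^2$-cube and keep only the $J^{O(1)}$ tubes meeting it. Discard coefficients smaller than $J^{-M}\max|c_\gamma|$. At a logarithmic cost, we may then assume that $|c_\gamma|\approx h_j$ and $D_\gamma\approx D_j$ for the packets of $v_j$. We may also restrict the integral to a union $U$ of $J^{1/2}$-cubes, each meeting about $\mu_j\ge1$ tubes of $v_j$. Put
$$e_j=\mu_jh_j^2,\qquad\Sigma_j=J^{1+n/2}\sum_{\gamma\text{ in }v_j}|c_\gamma|^2.$$
Let $e,D,\Sigma$ be the geometric means of the $e_j,D_j,\Sigma_j$.

Apply Lemma 2.1 without $H$, with $q=2$ and $K\approx J^{1/2}$, to the measure with masses $|c_\gamma|^2$ at the points $(J^{-1-\varepsilon'}y,\eta)$. With sums over the packets of $v_j$, it gives
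$$e_j^2|U|\lessapprox J\sum_\sigma\sigma^{1-2n}\sum_{|\gamma-\gamma'|\le\sigma}|c_\gamma|^2|c_{\gamma'}|^2\lessapprox D_j\Sigma_j.$$
On each cube of $U$, use multilinear restriction and local $L^2$ orthogonality. Then
$$\int_U\prod|v_j|^{2/n}\lessapprox|U|e^{d/n}\lessapprox D\Sigma\,e^{-(d-2)/n}.$$
Refined decoupling and Hölder give
$$\int_U\prod|v_j|^{p_0/d}\lessapprox e^{2/n}\Sigma.$$
Now $p=\frac2d\cdot\frac{2d}n+\frac{d-2}d\,p_0$. When we apply Hölder with these weights, the powers of $e$ cancel:
$$\int_U\prod|v_j|^{p/d}\lessapprox D^{2/d}\Sigma\lesssim J^{1+n/2}\sum|c_\gamma|^2D_\gamma^{2/d}.$$

Altogether, $\mathbf C(J)\le C_\varepsilon B^\varepsilon\mathbf C(J/B^2)+C_{B,\varepsilon}J^\varepsilon$. The induction closes once $C_\varepsilon B^{-\varepsilon}\le\frac12$. ∎

## 4. Phase space and wave packets

In Sections 4–7 we work at unit frequency. Thus $\lambda$ is large, $g$ is uniformly elliptic, and
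$$|\partial^jg|\lesssim\lambda^{-j},\qquad j=0,1,2.\tag{4.1}$$
Fix $0<\delta<1/10$ and put $\kappa=\lambda^{-\delta}$. Let $u(t)=e^{-it\sqrt L}u(0)$, where $u(0)\in L^2$ has spectral support in $|\sqrt L-1|\le\kappa$. Put
$$\mathcal E=\lambda^{-1}\|u(0)\|_2.$$
Implicit constants may depend on $\delta$. From now on, $\lessapprox$ allows a factor $C_\varepsilon\lambda^\varepsilon$ for every $\varepsilon>0$. All scales $\rho,r,R$ lie in $[\kappa^{-3},\lambda]$.

**Lemma 4.1.** *There is a smooth Fourier cutoff $P$ to a fixed annulus $\mathcal A$ such that $\|(1-P)u(t)\|_{H^1}\lesssim\mathcal E$.*

*Proof.* Write $1-P=P_0+P_\infty$, with cutoffs to sufficiently low and sufficiently high frequencies. By ellipticity, $\|P_jw\|_{H^1}^2\lesssim|\langle(L-1)P_jw,P_jw\rangle|$. Since $\|[g,P_j]\|_{2\to2}\lesssim\lambda^{-1}$, it follows that
$$\|P_jw\|_{H^1}\lesssim\|P_j(L-1)w\|_2+\lambda^{-1}\|w\|_{H^1}.$$
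Iterate this $\lceil1/\delta\rceil$ times, using $\|(L-1)^ku\|_{H^1}\lesssim_k\kappa^k\|u(0)\|_2$. ∎

### Geometry

Let $Z=\mathbb R^d\times S^n$. To $z=(x,\omega)$ associate the covector $\xi=(g(x)\omega\cdot\omega)^{-1/2}\omega$. Let $\Phi_t$ be the flow on $Z$ given by
$$\dot x=g(x)\xi,\qquad\dot\xi=-\tfrac12\nabla_x(g\xi\cdot\xi).$$
Define
$$d_\rho(z,z')=|\omega-\omega'|+\rho^{-1}|x-x'|+\big(\rho^{-1}|\omega\cdot(x-x')|\big)^{1/2}.$$
This is a doubling quasi-metric. Its balls $B_\rho(z,s)$ have measure about $\rho^ds^{2d}$ for $s\le1$.

**Lemma 4.2.** *For $|t|\lesssim\rho$, the map $\Phi_t$ is bi-Lipschitz for $d_\rho$, and its Jacobian is comparable to $1$.*

*Proof.* For two trajectories, Gronwall's inequality shows that $|\xi-\xi'|+\rho^{-1}|x-x'|$ stays comparable to its initial value. This also gives the Jacobian bound. Using $g(x)\xi\cdot\xi=g(x')\xi'\cdot\xi'=1$ and Taylor's formula, we find
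$$\frac d{dt}\,\xi\cdot(x'-x)=-\tfrac12g(x')(\xi'-\xi)\cdot(\xi'-\xi)+O(\lambda^{-2}|x'-x|^2).\tag{4.2}$$
The right side is $O(d_\rho(z,z')^2)$, which controls the last term of $d_\rho$. ∎

Fix $N=10d$. For $\rho^{-1/2}\le s\le1$, put
$$A_{\rho,s}F(z)=\Big(\frac1{\rho^ds^{2d}}\int_Z\frac{|F(z')|^2\,dz'}{(1+d_\rho(z,z')/s)^N}\Big)^{1/2},\qquad\|F\|_{\rho,s}=\|A_{\rho,s}F\|_{L^p(Z)}.$$
Write $A_\rho=A_{\rho,\rho^{-1/2}}$. For $s'\le s$, the doubling property gives
$$A_{\rho,s}F(z)\lesssim(1+d_\rho(z,z')/s)^{N/2}A_{\rho,s}F(z'),\qquad A_{\rho,s}A_{\rho,s'}F\approx A_{\rho,s}F,\tag{4.3}$$
$$\|F\|_{\rho,s}^p\approx\int\Big(\frac1{\rho^ds^{2d}}\int_{B_\rho(z,s)}|F|^2\Big)^{p/2}dz\approx\int|F|^2(A_{\rho,s}F)^{p-2}\lesssim\|F\|_p^p.\tag{4.4}$$
Combining these with $A_{\rho,s'}F\le(s/s')^dA_{\rho,s}F$, we obtain
$$\|F\|_{\rho,s}\lesssim\|F\|_{\rho,s'}\lesssim(s/s')^\vartheta\|F\|_{\rho,s},\qquad\vartheta=\frac{2d}{d+2}\in[1,2).\tag{4.5}$$

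### Packets

A *$\rho$-packet at $z=(x,\omega)$* is a function $\psi$ with spectrum in $\{|\eta|\approx1,\ |\eta/|\eta|-\omega|\lesssim\rho^{-1/2}\}$ such that
$$|\psi(y)|\lesssim\rho^{-n/4}\big(1+|\omega\cdot(y-x)|+\rho^{-1/2}|y-x|\big)^{-10N}.$$

Fix $\chi\in\mathcal S(\mathbb R^d)$ with spectrum in the unit ball and $\chi(0)=(2\pi)^{-d}$. Let $a(\theta)=\int\mathsf a(k)e^{ik\theta}dk$, where $\mathsf a\in C_c^\infty(0,\infty)$ equals $k^n$ near the set of radii of $\mathcal A$. Put
$$\phi^\rho_z(y)=\rho^{-n/4}a(\omega\cdot(y-x))\,\chi(\rho^{-1/2}(y-x)),\qquad W_\rho w(z)=\langle w,\phi^\rho_z\rangle.$$
By polar coordinates, $w\mapsto\rho^{n/4}\int W_\rho w(\cdot,\omega)\,d\omega$ is a Fourier multiplier equal to $1$ on $\mathcal A$. Insert a smooth Fourier cutoff equal to $1$ on the spectrum of $\phi^\rho_{0,\omega}$. For $w$ with spectrum in $\mathcal A$, this gives
$$w=\int_ZW_\rho w(z)\,\psi_z\,dz,\tag{4.6}$$
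where $\psi_z$ is a $\rho$-packet at $z$.

Now pair the multiplier identity with any $\rho$-packet $\psi$ at $z$. Only directions within $O(\rho^{-1/2})$ of $\omega$ contribute. Hence Cauchy–Schwarz gives $|\langle w,\psi\rangle|\lesssim A_\rho W_\rho w(z)$, provided that either $w$ or $\psi$ has spectrum in $\mathcal A$.

Define $\widetilde W_\rho$ in the same way for a larger annulus $\widetilde{\mathcal A}$, whose radii contain a neighbourhood of $\operatorname{supp}\mathsf a$. Put $\mathcal M_\rho w=A_\rho\widetilde W_\rho w$. Then
$$|\langle w,\psi\rangle|\lesssim\mathcal M_\rho w(z)\tag{4.7}$$
for every $w$ and every $\rho$-packet $\psi$ at $z$ with spectrum in $\widetilde{\mathcal A}$. All packets to which we apply (4.7) have this property. Also,
$$\mathcal M_\rho w\lesssim A_\rho W_\rho w\qquad\text{if }\operatorname{supp}\widehat w\subset\mathcal A.\tag{4.8}$$

**Lemma 4.3.** *Suppose $s^{-2}\le r\le\rho^2s^2$. Let $\Theta$ be a cap of radius $O(s)$ about $\omega_0$, and let*
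$$\mu(y)=\Big(1+\frac{|y-x_0|}{\rho s}+\frac{|\omega_0\cdot(y-x_0)|}{\rho s^2}\Big)^{\pm N}.$$
*For every measurable family of $r$-packets $\psi_z$, the map $F\mapsto\int F(z)\psi_z\,dz$ is bounded from $L^2(\mathbb R^d\times\Theta,\mu(x)dz)$ to $L^2(\mu)$. The map $w\mapsto\langle w,\psi_z\rangle$ is bounded in the opposite direction. The same holds with $\mu=1$ and $\Theta=S^n$.*

*Proof.* Convolve $\mu$ with a nonnegative band-limited Schwartz function adapted to the box $\rho s^2\times(\rho s)^n$. This gives a comparable weight with spectrum in a small multiple of the dual box. Frequencies in that box have components $O(1/(\rho s))=O(r^{-1/2})$ perpendicular to any direction in $\Theta$. Thus, for the new weight, $\langle\psi_z,\mu\psi_{z'}\rangle=0$ unless $|\omega-\omega'|\lesssim r^{-1/2}$.

For $\omega\in\Theta$ we also have
$$\mu(y)/\mu(x)\lesssim(1+|\omega\cdot(y-x)|+r^{-1/2}|y-x|)^N.$$
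Therefore $\int|\langle\psi_z,\mu\psi_{z'}\rangle|(\mu(x)\mu(x'))^{-1/2}dz'\lesssim1$. Schur's test proves the first assertion, and duality gives the second. ∎

In particular, $\|\mathcal M_\rho w\|_2+\|\mathcal M_\rho w\|_\infty\lesssim\|w\|_2$. By Lemma 4.1, we may therefore interchange $u$ and $Pu$ in all the phase-space norms below, at cost $O(\mathcal E)$.

Lemma 4.3 also gives $A_{\rho,s}\widetilde W_\rho w\lesssim s^{-n/2}\|w\|_\infty$, because the decaying weight has integral about $\rho^ds^{d+1}$. Interpolation with $L^2$ yields
$$\|\mathcal M_\rho w\|_{\rho,s}^p\lesssim s^{-2n/d}\|w\|_p^p.\tag{4.9}$$

**Lemma 4.4.** *Let $s^{-2}\le r,r'\le\rho^2s^2$, and let $w$ have spectrum in $\mathcal A$. Let $b\in L^\infty$ have spectrum in $\{|\eta|\lesssim s\}$, with no restriction if $s=1$. For multi-indices $|\beta|,|\beta'|\le1$,*
$$A_{\rho,s}\widetilde W_r\big(\partial^\beta(b\,\partial^{\beta'}w)\big)\lesssim\|b\|_\infty\,A_{\rho,s}W_{r'}w.$$

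*Proof.* Fix a ball $B=B_\rho((x_0,\omega_0),s)$, and expand $w$ by (4.6) at scale $r'$. By Fourier support, only directions in a cap $\Theta$ of radius $O(s)$ affect the transform on $B$. Apply both parts of Lemma 4.3 with the decaying weight, placing the derivatives on the packets. We get
$$\int_B\big|\widetilde W_r\partial^\beta(b\,\partial^{\beta'}w)\big|^2\lesssim\|b\|_\infty^2\int_{\mathbb R^d\times\Theta}|W_{r'}w|^2\mu\lesssim\|b\|_\infty^2\,|B|\,\big(A_{\rho,s}W_{r'}w(x_0,\omega_0)\big)^2.$$
Now average over the centre of $B$ and use (4.3). ∎

## 5. Propagation

Fix $\rho$. We use three families of norms $[\,\cdot\,]_t$ on functions on $Z$:

- **(a)** $[F]_t=\|F\|_{\rho,s}$.
- **(b)** $[F]_t=\|F\|_p$.
- **(c)** For $\rho=\lambda$ and a fibre $\Lambda=\{y_0\}\times S^n$, $[F]_t=\|m_tF\|_2$, where $m_t(z)=\lambda^{-1/2}+\min\{1,d_\lambda(z,\Phi_t\Lambda)\}$.

For $|h|\le\rho$, they satisfy
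$$[F\circ\Phi_h]_t\approx[F]_{t+h},\qquad[F]_t\lesssim\langle h\rangle^{1/2}[F]_{t+h}.\tag{5.1}$$
This follows from Lemma 4.2 and, in case (c), from $d_\lambda(z,\Phi_hz)\lesssim(|h|/\lambda)^{1/2}$. In case (b), (5.1) holds for all $|h|\le\lambda$. Moreover,
$$A_{\rho,\sigma}F_1\le A_{\rho,\sigma}F_2\quad\Longrightarrow\quad[A_\rho F_1]_t\lesssim(\rho^{1/2}\sigma)^\vartheta[F_2]_t.\tag{5.2}$$
In cases (a) and (b), this follows from (4.3)–(4.5). In case (c), use $\|(m_t+\sigma)A_{\rho,\sigma}F\|_2\approx\|(m_t+\sigma)F\|_2$ and $m_t+\sigma\lesssim\rho^{1/2}\sigma\,m_t$.

Let $g_\rho$ be a smooth Fourier truncation of $g$ to frequencies $\lesssim\rho^{-1/2}$, and put $L_\rho=-\operatorname{div}g_\rho\nabla$. Then $\|g-g_\rho\|_\infty\lesssim\rho\lambda^{-2}$. Define $\mathcal Y(t)=[\mathcal M_\rho u(t)]_t$ and
$$E_1=\lambda^{-1}\mathcal M_\rho u+\mathcal M_\rho(L-L_\rho)u,$$
$$E_0=\kappa\mathcal M_\rho u+\mathcal M_\rho(\sqrt L-1)u+\mathcal M_\rho(L-1)u+E_1.$$

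**Lemma 5.1.** *We have*
$$[E_1(t)]_t\lesssim\lambda^{-1}(\mathcal Y(t)+\mathcal E),\qquad[E_0(t)]_t\lesssim\kappa^{1/2}\sup_{|h|\le\kappa^{-2}}\mathcal Y(t+h)+\mathcal E.$$

*Proof.* Split $g-g_\rho$ into pieces $b_k$ of frequency $\lesssim2^k\rho^{-1/2}$, with the last piece containing all frequencies $\gtrsim1$. Then $\|b_k\|_\infty\lesssim\rho\lambda^{-2}2^{-2k}$. Lemma 4.4 and (5.2) give
$$[\mathcal M_\rho(L-L_\rho)Pu]_t\lesssim\rho\lambda^{-2}\sum_k2^{(\vartheta-2)k}(\mathcal Y(t)+\mathcal E).$$
The series converges since $\vartheta<2$. By Lemmas 4.1 and 4.3, the part $(1-P)u$ contributes $O(\rho\lambda^{-2}\mathcal E)$. This proves the first bound.

By the spectral support of $u$, both $(\sqrt L-1)u$ and $(L-1)u$ are convolutions of $u$ in time with kernels of size $O(\kappa^2\langle\kappa h\rangle^{-M})$. Use (5.1) for $|h|\le\kappa^{-2}$. The remaining tail is $O(\mathcal E)$. ∎

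Let $\Psi(\theta,Y)$ be a Schwartz function on $\mathbb R\times\mathbb R^d$ with spectrum in $|\xi|^{-1}\operatorname{supp}\mathsf a\times B(0,1)$. Write
$$\phi_z[\Psi](y)=\rho^{-n/4}\Psi\big(\xi\cdot(y-x),\ \rho^{-1/2}(y-x)\big).$$
The thin spectral window gives
$$\big|\langle u(t),\phi_z[(\partial_\theta-i)\Psi]\rangle\big|\lesssim E_0(t,z),\tag{5.3}$$
with a constant controlled by a fixed Schwartz seminorm of $\Psi$. To see this, put $\Psi_1=-(\partial_\theta+i)^{-1}\Psi$. Then $(L_\rho-1)\phi_z[\Psi_1]$ differs from $\phi_z[(\partial_\theta-i)\Psi]$ by $\rho^{-1/2}$ times a packet. Now apply (4.7).

Finally, put
$$G(z)=g(x)-g(x)\xi\otimes g(x)\xi,\qquad\mathcal D_z=G(z):\nabla^2.$$
The matrix $G(z)$ annihilates $\omega$ and is uniformly positive on $\omega^\perp$. So $\mathcal D_z$ is a constant-coefficient Laplacian along $\omega^\perp$.

**Proposition 5.2.** *Let $J=1$, or, in case (b), let $1\le J\le\lambda/\rho$. For $|t|\le J\rho$,*
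$$W_\rho u(t)(\Phi_tz)=\langle e^{it\mathcal D_z/2}u(0),\phi^\rho_z\rangle+\mathrm{Err}_t(z),\tag{5.4}$$
*where*
$$[\mathrm{Err}_t]_0\lesssim J^C\Big(\big(\kappa^{1/2}+|t|/\lambda\big)\sup_{\operatorname{dist}(\tau,[0,t])\le\kappa^{-2}}\mathcal Y(\tau)+\mathcal E\Big).\tag{5.5}$$
*Moreover,*
$$\mathcal Y(t)\lesssim\mathcal Y(t_0)+\mathcal E\qquad\text{for }|t-t_0|\le\rho.\tag{5.6}$$

*Proof.* Write $(x(\tau),\xi(\tau))$ for the trajectory $\Phi_\tau z$. Set
$$\chi_\tau=\exp\Big(\frac i{2\rho}\int_t^\tau\mathcal D_{\Phi_{\tau'}z}\,d\tau'\Big)\chi,\qquad\Psi=a(\theta/|\xi(\tau)|)\chi_\tau(Y),\qquad\phi=\phi_{\Phi_\tau z}[\Psi].$$
In the following computation, $O(\epsilon)$ for a function means $J^C\epsilon$ times a packet at $\Phi_\tau z$. Multiplication by polynomials and by $g_\rho$ preserves the required Fourier support.

For $\theta=\xi\cdot(y-x)$ we have $\dot\theta=-1+\dot\xi\cdot(y-x)$. Also $|\dot\xi|+|\ddot x|\lesssim\lambda^{-1}$ and $|\ddot\xi|\lesssim\lambda^{-2}$. Modulo $O(\lambda^{-1}+\rho^{-3/2})$, the function $(\partial_\tau^2+L_\rho)\phi$ is therefore $\rho^{-n/4}$ times
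$$(\dot\theta^2-g_\rho\xi\cdot\xi)\Psi_{\theta\theta}-2\rho^{-1/2}(\dot\theta\dot x+g_\rho\xi)\cdot\nabla_Y\Psi_\theta+\rho^{-1}(\dot x\otimes\dot x-g_\rho):\nabla_Y^2\Psi+2\dot\theta\Psi_{\tau\theta},$$
where $g_\rho=g_\rho(y)$. By Hamilton's equations and Taylor's formula, the first bracket has size at most $C\rho\lambda^{-2}\langle Y\rangle^2$, and the second at most $C\rho^{1/2}\lambda^{-1}\langle Y\rangle$. So the first two terms contribute $O(\lambda^{-1})$.

Up to the same error, the last two terms are $-\rho^{-1}G:\nabla_Y^2\Psi$ and $-i\rho^{-1}G:\nabla_Y^2\Psi_\theta$. Thus
$$(\partial_\tau^2+L_\rho)\phi=-i\rho^{-1}\phi_{\Phi_\tau z}[(\partial_\theta-i)\,G:\nabla_Y^2\Psi]+O(\lambda^{-1}+\rho^{-3/2}).$$
Similarly,
$$\partial_\tau\phi=-i\phi-\phi_{\Phi_\tau z}[(\partial_\theta-i)\Psi]+O(\rho^{-1/2}).$$

Let $\Omega=\langle u,\partial_\tau\phi\rangle-\langle\partial_\tau u,\phi\rangle$, so that $\dot\Omega=\langle u,(\partial_\tau^2+L)\phi\rangle$. By (4.7), (5.3) and $\partial_\tau u=-i\sqrt Lu$,
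$$|\Omega-2i\langle u,\phi\rangle|\lesssim J^CE_0,\qquad|\dot\Omega|\lesssim J^C(\rho^{-1}E_0+E_1),$$
where the $E_j$ are evaluated at $(\tau,\Phi_\tau z)$.

At $\tau=t$ we have $\phi=\phi^\rho_{\Phi_tz}$. At $\tau=0$ we have $\phi=e^{-it\mathcal D_z/2}\phi_z^\rho+O(|t|/\lambda)$, because $|G(\Phi_\tau z)-G(z)|\lesssim|\tau|/\lambda$. Integrating $\dot\Omega$ and using (5.1) and Lemma 5.1 proves (5.5).

Now take $J=1$. The main term of (5.4) is $O(\mathcal M_\rho u(0)(z))$, by (4.7). Also $\mathcal Y(t)\lesssim[W_\rho u(t)]_t+\mathcal E$, by (4.8) and (5.2). Put $S(T)=\sup_{|t|\le T}\mathcal Y(t)$. For a small constant $c>0$, we obtain
$$S(T)\le C(\mathcal Y(0)+\mathcal E)+\tfrac12S(T+\kappa^{-2}),\qquad T\le2c\rho.$$
We have $S\lesssim\lambda\mathcal E$ and $\kappa^{-2}\log\lambda\ll\rho$. Iterating $\lceil\log_2\lambda\rceil$ times gives $S(c\rho)\lesssim\mathcal Y(0)+\mathcal E$. The same argument applies from any initial time, and boundedly many repetitions give (5.6). ∎

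## 6. One step of the iteration

Let $K\approx\kappa^{-1/C_1}$ be dyadic. We choose $C_1=C_1(d)$ so large that $K^C\kappa^{1/2}\le K^{-1}$ for all the exponents $C$ in this section. Let $\rho_0\in[\kappa^{-3},4\kappa^{-3})$ be a power of $4$.

**Proposition 6.1.** *Let $\rho\ge\rho_0$, $R=K\rho\le\kappa\lambda$, and let $s\in[\rho^{-1/2},\rho_0^{-1/2}]$ be dyadic. Then*
$$\frac1R\int_0^R\|\mathcal M_\rho u(t)\|_{\rho,s}^p\,dt\lessapprox\sum_{R^{-1/2}\le s'\le s}\Big(\frac{s'}s\Big)^{2/d}\|\mathcal M_Ru(0)\|_{R,s'}^p+K^C\mathcal E^p.$$

### Proof when $\rho s^2\ge K$

Here $R\le\rho^2s^2$, so Lemma 4.4 gives $\|\mathcal M_\rho u(t)\|_{\rho,s}\lesssim\|W_Ru(t)\|_{\rho,s}+\mathcal E$. Put $F=\mathcal M_Ru(0)$. Proposition 5.2 at scale $R$ gives
$$|W_Ru(t)|\lesssim(F+|\mathrm{Err}_t|)\circ\Phi_{-t}.$$
Since $\|\cdot\|_{\rho,s}\le K^{d/2}\|\cdot\|_{R,s}$, the error contributes $O(K^{d/2}(\kappa^{1/2}\|F\|_{R,s}+\mathcal E))$. This is acceptable. It remains to prove
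$$\frac1R\int_0^R\|F\circ\Phi_{-t}\|_{\rho,s}^p\,dt\lessapprox\sum_{1/K\le\sigma\le1}\sigma^{2/d}\|F\|_{R,\sigma s}^p.\tag{6.1}$$
Note that $s/K\ge R^{-1/2}$. By (4.4), the left side of (6.1) is comparable to
$$\frac1R\int_0^R\int_Z\Big(\frac1{\rho^ds^{2d}}\int_{d_\rho(\Phi_tz,\Phi_t\tilde z)\le s}F(\tilde z)^2\,d\tilde z\Big)^{p/2}dz\,dt.\tag{6.2}$$

Cover $Z$ by boundedly overlapping balls $B=B_R(z_0,s)$. If $z\in B$, then $\tilde z$ in (6.2) lies in a fixed dilate $B^*$, by Lemma 4.2. After a linear change of variables, which distorts distances and measures by bounded factors, assume that $g(x_0)=I$ and $\xi_0=e_d$.

For a trajectory starting in $B^*$, put $T=t/R$ and
$$X=\frac{x(t)-x_0(t)}{Rs},\qquad V=\frac{\xi(t)-\xi_0(t)}s,\qquad H=\frac{\xi_0(t)\cdot(x(t)-x_0(t))}{Rs^2}.$$
These quantities are bounded. Recall that $s\le\kappa$ and $R/\lambda\le\kappa$. At $t=0$ we have $X_d=sH=O(\kappa)$, and the constraint $g\xi\cdot\xi=1$ gives $V_d=O(\kappa)$. Hamilton's equations and (4.2) give
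$$\frac{dX}{dT}=V+O(\kappa),\qquad\frac{dV}{dT}=O(\kappa),\qquad\frac{dH}{dT}=-\frac{|V|^2}2+O(\kappa).$$

Use $\iota(z)=(X',V',H)|_{t=0}$ as coordinates on $B^*$, where primes denote the first $n$ components. Then $dz\approx|B|\,dX'dV'dH$ and
$$(X'(t),H(t))=\pi_T\iota(z)+O(\kappa).$$
If $d_\rho(\Phi_tz,\Phi_t\tilde z)\le s$, then $|x(t)-\tilde x(t)|\lesssim\rho s$ and $|\xi_0(t)\cdot(x(t)-\tilde x(t))|\lesssim\rho s^2$. Hence $|\pi_T\iota(z)-\pi_T\iota(\tilde z)|\lesssim1/K$.

Let $m=(F^2\mathbf 1_{B^*})\circ\iota^{-1}$. Right translation by an element of $B_{1/K}$ moves $\pi_T$ by $O(1/K)$. So, by Young's inequality, the contribution of $z\in B$ to (6.2) is at most a constant times
$$|B|\,\|\mathcal TS_{1/K}m\|_{p/2}^{p/2}.$$

For two points of $B^*$, at time zero,
$$\xi\cdot(\tilde x-x)=Rs^2\big(\tilde H-H+V'\cdot(\tilde X'-X')+O(\kappa^2)\big).$$
Consequently, for $\sigma\ge1/K$, the condition $\iota(\tilde z)\in\iota(z)B_\sigma$ implies $d_R(z,\tilde z)\lesssim\sigma s$. Thus $S_\sigma m(\iota(z))\lesssim(A_{R,\sigma s}F(z))^2$. By Lemma 2.1 with $q=p/2$, the contribution of $B$ is
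$$\lessapprox\sum_\sigma\sigma^{2/d}\int_{B^*}F^2(A_{R,\sigma s}F)^{p-2}.$$
Summing over $B$ and using (4.4) proves (6.1).

### Proof when $\rho s^2<K$

Put $r=s^{-2}$ and $J=R/r$. Then $r\ge\kappa^{-3}$ and $K\le J\le K^2\ll r^{1/2}$. Lemma 4.4 gives $\|\mathcal M_\rho u\|_{\rho,s}\lesssim\|\mathcal M_ru\|_p+\mathcal E$. It therefore suffices to bound the finite quantity
$$I^p=\frac1R\int_0^R\|\mathcal M_ru(t)\|_p^p\,dt.$$
Call a term *harmless* if its norm in $L^p([0,R]\times Z,\ R^{-1}dt\,dz)$ is $O(K^{-1}I+K^C\mathcal E)$. Such terms can be absorbed.

We use Section 5 at scale $r$, with the norm (b). By (5.6),
$$\|\mathcal M_ru(\tau)\|_p\lesssim JI+\mathcal E\qquad\text{if }\operatorname{dist}(\tau,[0,R])\le\kappa^{-2}.$$
Hence $\mathrm{Err}_t$ and $J^CE_0(0)$ are harmless. By (4.8) and (5.4), it remains to estimate the norm of
$$(e^{it\mathcal D_{(x,\omega)}/2}w_\omega)(x),\qquad w_\omega=W_ru(0)(\cdot,\omega).$$

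**Step 1: freezing and expanding.** Fix $\omega$ and an affine hyperplane $\Pi$ perpendicular to $\omega$. Tile $\Pi$ by cubes $Q$ of side $J^2r^{1/2}$. On $Q$, replace $\mathcal D_{(x,\omega)}$ by its value $\mathcal D_Q$ at the centre. By (4.7) the error is $O(J^Cr^{1/2}\lambda^{-1}\mathcal M_ru(0))$, which is harmless.

Choose $\varphi$ with $\widehat\varphi\in C_c^\infty((-1,1)^n)$ and $\sum_{k\in\mathbb Z^n}|\widehat\varphi(\cdot-k)|^2=1$. By Poisson summation, on $\Pi$ we have
$$w_\omega=\sum_\gamma c_\gamma\varphi_\gamma,\qquad\varphi_\gamma(x)=e^{i\eta\cdot(x-y)}\varphi\Big(\frac{x-y}{R^{1/2}}\Big),\qquad c_\gamma=R^{-n/2}\int_\Pi w_\omega\overline{\varphi_\gamma}.$$
Here $\gamma=(y,\eta)$, where $y$ runs over an $R^{1/2}$-lattice in $\Pi$, and $\eta$ over an $R^{-1/2}$-lattice in $\omega^\perp$, with $|\eta|\lesssim s$.

In time $R$ these packets travel a distance $O(Jr^{1/2})$. So on $Q$ the terms with $y\notin3Q$ carry a factor $J^{-M}$ with summable tails. They are harmless.

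**Step 2: using the spectral window.** Put $k_y=(g(y)\omega\cdot\omega)^{-1/2}$. Define $a_y$ in the same way as $a$, after multiplying $\mathsf a$ by a smooth cutoff at scale $1/J$ that equals $1$ near $k_y$. Then $a-a_y=(\partial_\theta-ik_y)b_y$, where the relevant seminorms of $b_y$ are $O(J^C)$.

Write $c_\gamma=c_\gamma'+c_\gamma''$, where $c'_\gamma$ is obtained by replacing $a$ by $a_y$ in the definition of $w_\omega$. Since $|k_x-k_y|\lesssim\kappa R^{-1/2}|x-y|$, (5.3) gives
$$|c_\gamma''|\lesssim J^CR^{-n/2}\int_\Pi\langle R^{-1/2}(x-y)\rangle^{-N}E_0(0,x,\omega)\,dx.$$
Thus $R^{n/2}\sum|c_\gamma''|^p\lesssim J^C\int_\Pi E_0(0,x,\omega)^p\,dx$. There are only $O(J^{n/2})$ values of $\eta$, so the terms $c''_\gamma$ are harmless.

We have $c'_\gamma=\langle u(0),\psi_\gamma\rangle$, where
$$\psi_\gamma(x')=r^{-n/4}a_y(\omega\cdot(x'-y))\,R^{-n/2}\int_\Pi\chi(r^{-1/2}(x'-x))\varphi_\gamma(x)\,dx.$$
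On the spectrum of $\psi_\gamma$, the component in $\omega^\perp$ is $\eta+O(R^{-1/2})$, and the component along $\omega$ is $k_y+O(1/J)$. Let $\nu_\gamma$ be the direction of $k_y\omega+\eta$. Since $s/J\le R^{-1/2}$, the spectrum lies within angle $O(R^{-1/2})$ of $\nu_\gamma$. For the same reason,
$$|\psi_\gamma(x')|\lesssim J^{-n/4}R^{-n/4}J^{-1}\big(1+J^{-1}|\nu_\gamma\cdot(x'-y)|+R^{-1/2}|x'-y|\big)^{-M}.$$

Insert $1=\int b(\nu_\gamma\cdot(x'-y)-h)\,dh$, where $b\in\mathcal S(\mathbb R)$ has spectrum close to $0$. This writes $\psi_\gamma$ as a superposition of $R$-packets at the points $(y+h\nu_\gamma,\nu_\gamma)$. By (4.7),
$$|c'_\gamma|\lesssim J^{-n/4}\int J^{-1}\langle h/J\rangle^{-M}\mathcal M_Ru(0)(y+h\nu_\gamma,\nu_\gamma)\,dh.\tag{6.3}$$

Define
$$F(x,\nu)=\int J^{-1}\langle h/J\rangle^{-N}\mathcal M_Ru(0)(x+h\nu,\nu)\,dh.$$
The map $(x,\nu)\mapsto(x+h\nu,\nu)$ preserves measure and distorts $d_R$ by at most $C\langle h/R\rangle$. Therefore
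$$\|F\|_{R,s'}\lesssim\|\mathcal M_Ru(0)\|_{R,s'}.\tag{6.4}$$
For a fixed constant $A\ge1$, consider the sets
$$U_\gamma^A=\{(x,\nu):\ |\nu-\nu_\gamma|\le R^{-1/2},\ |x-y|\le R^{1/2},\ |\omega\cdot(x-y)|\le AJ\}.$$
They have bounded overlap and measure about $J$. Each point of $U^A_\gamma$ is within $d_R$-distance $O(R^{-1/2})$ of $(y+h\nu_\gamma,\nu_\gamma)$, for some $|h|\lesssim J$. So (6.3) and (4.3) give
$$|c'_\gamma|\lesssim_AJ^{-n/4}\inf_{U_\gamma^A}F.\tag{6.5}$$

**Step 3: applying Theorem 3.1.** Rescale space by about $r^{1/2}$ and time by about $r$, and make a linear change that turns $\mathcal D_Q$ into the Laplacian. After multiplication by a band-limited time cutoff, the functions $e^{it\mathcal D_Q/2}\varphi_\gamma$ have the form required in Theorem 3.1, with a uniformly bounded profile. Summing over $Q$, we get
$$\sum_Q\frac1R\int_0^R\int_Q\Big|\sum_{y\in3Q}c'_\gamma e^{it\mathcal D_Q/2}\varphi_\gamma\Big|^p\lessapprox R^{n/2}\sum_\gamma|c'_\gamma|^2\sum_{J^{-1/2}\le\sigma\le1}D_{\gamma,\sigma}^{2/d},\tag{6.6}$$
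where
$$D_{\gamma,\sigma}=\sigma^{1-2n}J^{-n/2}\sum_{|\tilde y-y|\lesssim R\sigma s,\ |\tilde\eta-\eta|\lesssim\sigma s}|c'_{\tilde\gamma}|^2.$$

Fix $z=(x,\nu)\in U_\gamma^1$. For each $\tilde\gamma$ in the last sum, consider
$$\{(\tilde x,\tilde\nu):\ |\tilde\nu-\nu_{\tilde\gamma}|\le R^{-1/2},\ |\tilde x-\tilde y|\le R^{1/2},\ |\nu\cdot(\tilde x-x)|\le J\sigma^2\}.$$
Since $|\nu-\omega|\lesssim s$, we have $|\nu\cdot(\tilde y-x)|\lesssim J\ll R^{1/2}$. Hence this set has measure about $J\sigma^2$ and lies in $U^A_{\tilde\gamma}$, for a fixed large $A$. It also lies in $B_R(z,C\sigma s)$, because $J\sigma^2=R(\sigma s)^2$. That ball has measure about $(J\sigma^2)^d$. By (6.5) and bounded overlap,
$$D_{\gamma,\sigma}\lesssim\sigma^{1-2n}J^{-n}(J\sigma^2)^{d-1}\big(A_{R,\sigma s}F(z)\big)^2=\sigma\big(A_{R,\sigma s}F(z)\big)^2.$$

Use (6.5) again and average over $z\in U^1_\gamma$. The right side of (6.6) is then at most a constant times
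$$\sum_\sigma\sigma^{2/d}\,\frac1{s^nJ}\int_{|\nu-\omega|\lesssim s,\ \operatorname{dist}(x,\Pi)\le J}F^2(A_{R,\sigma s}F)^{p-2}\,dx\,d\nu.$$
Integration over the parallel hyperplanes $\Pi$ and over $\omega$ cancels the factor $(s^nJ)^{-1}$. By (4.4) and (6.4),
$$I^p\lessapprox\sum_{J^{-1/2}\le\sigma\le1}\sigma^{2/d}\|\mathcal M_Ru(0)\|_{R,\sigma s}^p+K^C\mathcal E^p.$$
This completes the proof of Proposition 6.1. ∎

## 7. The two endpoint estimates

**Proposition 7.1.** *We have*
$$\frac1\lambda\int_0^\lambda\|u(t)\|_p^p\,dt\lesssim\kappa^{-C}\big(\lambda^{(d-2)/d}\|u(0)\|_p^p+\mathcal E^p\big).$$

*Proof.* Define
$$\mathcal N(\rho)=\sum_{\rho^{-1/2}\le s\le\rho_0^{-1/2}}s^{2/d}\,\frac1\lambda\int_0^\lambda\|\mathcal M_\rho u(t)\|_{\rho,s}^p\,dt.$$
By (4.6), Lemma 4.1 and the embedding $H^1\subset L^p$, the quantity to be estimated is $O(\kappa^{-C}(\mathcal N(\rho_0)+\mathcal E^p))$.

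Cover $[0,\lambda]$ by boundedly overlapping subintervals of length $K\rho$, and apply Proposition 6.1 on each. By (5.6), the norm at the left endpoint is controlled by its average over the interval. Hence
$$\mathcal N(\rho)\lessapprox\mathcal N(K\rho)+K^C\mathcal E^p,\qquad\rho_0\le\rho\le\kappa\lambda/K.$$
After $O(1/\delta)$ steps we reach a scale $\rho\in(\kappa\lambda/K,\kappa\lambda]$. The number of steps is bounded independently of $\lambda$, so the total loss is still an arbitrarily small power of $\lambda$.

At this last scale, use $\|\cdot\|_{\rho,s}\le(\lambda/\rho)^{d/2}\|\cdot\|_{\lambda,s}$, then Lemma 4.4, then (5.6) at scale $\lambda$. We get
$$\|\mathcal M_\rho u(t)\|_{\rho,s}\lesssim\kappa^{-C}\big(\|\mathcal M_\lambda u(0)\|_{\lambda,s}+\mathcal E\big).$$
The result follows from (4.9), since $\sum_{\lambda^{-1/2}\le s\le1}s^{2(1-n)/d}\lesssim\lambda^{(d-2)/d}\log\lambda$. ∎

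Let $b$ be supported in $[1-\kappa,1+\kappa]$, with $|b^{(j)}|\lesssim_j\kappa^{-j}$. The kernel $\mathcal K_t$ of $e^{-it\sqrt L}b(\sqrt L)$ satisfies the standard bound
$$|\mathcal K_t(x,y)|\lesssim_M\big(1+\kappa(|x-y|-C|t|)_+\big)^{-M}.\tag{7.1}$$
Indeed, by Fourier inversion the operator is an integral in $\tau$ of $e^{-L}\cos(\tau\sqrt L)e^{-L}$, against a function of size $O(\sum_\pm\kappa\langle\kappa(\tau\pm t)\rangle^{-M})$. Now use finite propagation speed and the Gaussian upper bound for the kernel of $e^{-L}$ [A]. The same argument gives rapidly decaying kernels for fixed even $C_c^\infty$ functions of $\sqrt L$.

**Proposition 7.2.** *For $0\le t\le\lambda$ and all $y_0$, we have $\|\mathcal K_t(\cdot,y_0)\|_1\lesssim\kappa^{-C}\lambda^{n/2}$.*

*Proof.* Take $u(t)=\mathcal K_t(\cdot,y_0)$. Then $\|u(0)\|_2\lesssim1$, so $\mathcal E\lesssim\lambda^{-1}$. Use the norm (c). The packet bounds give $\|m_0\widetilde W_\lambda\delta_y\|_2\lesssim\lambda^{-1/2}\langle y-y_0\rangle$. Together with (7.1), this shows that $\mathcal Y(0)\lesssim\kappa^{-C}\lambda^{-1/2}$. By (5.6), the function $F=W_\lambda Pu(t)$ satisfies
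$$\|m_tF\|_2\lesssim\kappa^{-C}\lambda^{-1/2}.$$

By (7.1) it suffices to estimate $u(t)$ on a ball of radius $O(\lambda)$. There $(1-P)u$ contributes $O(\lambda^{d/2-1})$. Expand $Pu$ by (4.6), and split $Z$ into the sets where $m_t\approx s$, for dyadic $s\gtrsim\lambda^{-1/2}$.

The part with $s\approx1$ contributes $O(\lambda^{d/2}\|m_tF\|_2)$, by Cauchy–Schwarz. For smaller $s$, Lemma 4.2 shows that $\{m_t\approx s\}$ splits into $O(s^{-n})$ sets $B$, each contained in a $d_\lambda$-ball of radius $O(s)$. Lemma 4.3 with the growing weight gives
$$\Big\|\int_BF(z)\psi_z\,dz\Big\|_1\lesssim(\lambda^ds^{d+1})^{1/2}\|F\|_{L^2(B)}.$$
By Cauchy–Schwarz, the sum over $B$ is again $O(\lambda^{d/2}\|m_tF\|_2)$. There are $O(\log\lambda)$ values of $s$, and the result follows. ∎

## 8. Proofs of the theorems

**Proof of Theorem 1.** Bounded $\lambda$ is covered by the kernel bounds, and the two signs are related by complex conjugation. For large $\lambda$, split $\beta$ into $O(\lambda^\delta)$ pieces of relative width about $\lambda^{-\delta}$. Rescale space and time by the central frequency of a piece, which we again call $\lambda$. This gives (4.1) and an operator $e^{-it\sqrt L}b(\sqrt L)$ as in (7.1), for $0\le t\le\lambda$.

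For $p=p_*$, (7.1) allows us to assume that $f$ is supported in a cube of side $\lambda$. Put $u(0)=b(\sqrt L)f$. Then $\|u(0)\|_p\lesssim\kappa^{-d}\|f\|_p$, and Hölder's inequality gives
$$\mathcal E\lesssim\lambda^{-1+d/(d+2)}\|f\|_p\le\|f\|_p.$$
Since $\frac{d-2}{dp_*}=\frac{d-1}2-\frac d{p_*}$, Proposition 7.1 gives the required estimate with a loss $\lambda^{C\delta}$.

For $p=\infty$, use Proposition 7.2 and the symmetry of the kernel. Sum the pieces, choose $\delta$ small in terms of $\varepsilon$, and interpolate. ∎

**Proof of Theorem 2.** Write $\beta_\lambda=\beta(\sqrt L/\lambda)$. By the kernel bounds, these operators are uniformly bounded on $L^p$.

For $1<p<\infty$ and Lipschitz coefficients, $L$ maps $W^{2,p}$ to $L^p$, and elliptic regularity gives $\|w\|_{W^{2,p}}\lesssim\|Lw\|_p+\|w\|_p$. Also $\beta_\lambda=\lambda^{-2}\tilde\beta_\lambda L$, with $\tilde\beta\in C_c^\infty(0,\infty)$. Duality and interpolation therefore yield
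$$\|\beta_\lambda f\|_p\lesssim\lambda^{-\alpha}\|f\|_{W^{\alpha,p}},\qquad\|\beta_\lambda f\|_{W^{\alpha,p}}\lesssim\lambda^\alpha\|f\|_p,\qquad|\alpha|\le2.\tag{8.1}$$
If $g\in C^r$, then $L:W^{\alpha,p}\to W^{\alpha-2,p}$ for $|\alpha-1|<r$. By induction, the first inequality in (8.1) extends to $-2\le\alpha<r+1$. For $g\in C^{1,1}$ it thus holds for $-2\le\alpha<3$.

Next, we claim that
$$\|e^{\pm it\sqrt L}\beta_\lambda f\|_{L^q([0,1]\times\mathbb R^d)}\lesssim\lambda^{\alpha(p,q)+\varepsilon}\|f\|_p\tag{8.2}$$
at every vertex in the definition of $\mathcal R$:

- At $(0,0)$ and $\mathfrak P$, this is Theorem 1.
- At $(\frac12,\frac12)$, it follows from the spectral theorem.
- At $(\frac12,0)$, it follows from $\|\beta_\lambda\|_{2\to\infty}\lesssim\lambda^{d/2}$.
- At $\mathfrak S$, it follows from (8.1) and the Strichartz estimate for $C^{1,1}$ coefficients [S, T], which loses half a derivative.
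- At $\mathfrak Q$, needed only for $d\ge3$, it follows from (8.1) and [RS, Theorem 1.1], quoted in Section 1. At this point their hypotheses require only $C^{1,1}$ regularity.

The function $\alpha(p,q)$ is affine in $(1/p,1/q)$ on each of the two convex hulls. Hence (8.2) holds on $\mathcal R$ by interpolation.

Finally, decompose
$$u=\cos(t\sqrt L)u_0+L^{-1/2}\sin(t\sqrt L)u_1$$
dyadically in the spectrum of $\sqrt L$. The low-frequency part is controlled by the kernel bounds and elliptic regularity. We may assume that $\alpha$ is close to $\alpha(p,q)$. By (8.2) and the extended first inequality of (8.1), the piece at frequency $\lambda$ is bounded by
$$C\lambda^{\alpha(p,q)+\varepsilon-\alpha}\big(\|u_0\|_{W^{\alpha,p}}+\|u_1\|_{W^{\alpha-1,p}}\big).$$
This is summable when $\varepsilon<\alpha-\alpha(p,q)$. ∎
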